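\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{introA}{Theorem \ref{Main}}
\newtheorem*{introB}{Theorem \ref{Iso}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Lk}{\mathcal{L}^d_m}
\newcommand{\Lkbar}{\overline{\mathcal{L}}{}^d_m}
\newcommand{\LD}{\mathcal{LD}}
\newcommand{\LDbar}{\overline{\mathcal{LD}}}
\newcommand{\CD}{\mathcal{CD}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Cech}{\check{C}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\eps}{\varepsilon}
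\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ar}{Ar}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}

\title{Denominators of Bott--Taubes--Vassiliev cohomology classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Configuration space integrals turn graph cocycles into real cohomology classes of the space of long links in $\R^d$. Koytcheff showed that the class of an integer-valued cocycle becomes integral after multiplication by $N!\,2^{N-1}$ or $N!\,2^{2N-2}$, where $N$ is the number of edges. For $d\geq 5$ we replace this factor by a divisor of it that depends only on $\lfloor (n-k-1)/(d-2)\rfloor$, where $n$ is the order and $k$ the defect. No factor is needed when $n-k\leq d-2$, and a prime $p$ can occur only when $n-k>(p-1)(d-2)$. The proof shows that the integrals are eigenvectors of a Galois action. We also prove, for all $d\geq4$ and in all defects, that the integrals give an isomorphism from graph cohomology to the real cohomology of the space of long links.
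\end{abstract}

\maketitle

\section{Introduction}

This paper is about the arithmetic of configuration space integrals. Let $\Lk$ be the space of long links with $m$ components in $\R^d$, so that $m=1$ gives long knots. Following Kontsevich \cite{Kon} and Bott and Taubes \cite{BT}, Cattaneo, Cotta-Ramusino and Longoni \cite{CCL} and Koytcheff, Munson and Voli\'c \cite{KMV} used these integrals to define, for $d\geq4$, a chain map
\[
I\colon \LD\longrightarrow\Omega^*(\Lk)
\]
from a complex of graphs. A graph of order $n$ and defect $k$ goes to a form of degree $n(d-3)+k$.

By gluing configuration spaces, Koytcheff \cite[Theorem 6.1]{Koy} proved that these classes have bounded denominators. If $\gamma$ is a minimal integer-valued cocycle whose graphs have at most $N$ edges, then $[I(\gamma)]$ becomes integral after multiplication by $N!\,2^{N-1}$ for odd $d$, and by $N!\,2^{2N-2}$ for even $d$. He asked whether these factors are sharp \cite[Section 8.1]{Koy}. Our main result gives a much smaller factor, which decreases as $d$ grows. Put
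\[
w_i=2\quad (i\text{ odd}),\qquad\qquad w_i=2\prod_{(p-1)\mid i}p^{1+\nu_p(i)}\quad (i\text{ even}),
\]
where $p$ runs over primes and $\nu_p$ is the $p$-adic valuation. The sequence begins $2,24,2,240,2,504$.

\begin{introA}
Let $d\geq5$. Let $\gamma$ be a real graph cocycle of order $n\geq1$ and defect $k$ in which all chord diagrams have integer coefficients. Put
\[
j=\max\Bigl(0,\Bigl\lfloor\frac{n-k-1}{d-2}\Bigr\rfloor\Bigr),\qquad r=w_1w_2\cdots w_j .
\]
Then $r\,[I(\gamma)]$ lies in the image of $H^{*}(\Lk;\Z)\to H^{*}(\Lk;\R)$.
\end{introA}

In particular, $[I(\gamma)]$ is itself integral if $n-k\leq d-2$, and it is $p$-integral if $n-k\leq(p-1)(d-2)$. The number $r$ divides $n!\,2^{n-1}$, and $n\leq N$, so $r$ always divides Koytcheff's factor.

The other part of Koytcheff's theorem says that the classes are nontrivial in defect $0$. He also records the conjecture that they span all of the real cohomology. We prove both statements in every defect.

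\begin{introB}
For $d\geq4$, the map $I\colon H(\LD)\to H^*(\Lk;\R)$ is an isomorphism. It does not depend on the symmetric volume form used to define the integrals.
\end{introB}

The rational cohomology of these spaces was computed by Lambrechts, Turchin and Voli\'c \cite{LTV} for knots and by Songhafouo Tsopm\'en\'e \cite{ST} for links modulo immersions. See \cite{FTW} for graph models of more general embedding spaces. What Theorem \ref{Iso} adds is that the integrals on the link space realize the isomorphism. Injectivity was known in defect $0$ \cite{CCL} and for individual classes of positive defect, such as Sakai's \cite{Sak}.

To prove Theorem \ref{Main}, we write $\R^d=\R^{d-2}\times\C$ and use the factor $\C$ in two ways. As an algebraic variety, it gives a Galois action on a $p$-adic cochain model for the space of links, and eigenvectors of this action have small denominators. As a representation of the circle, it gives an equivariant version of $I$. With a Gaussian propagator, the equivariant integral of a graph of order $n$ restricts on the fixed set to exactly $u^n$ times the integral in $\R^{d-2}$, where $u$ generates $H^2(BS^1)$. This forces $[I(\gamma)]$ to be an eigenvector.

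Galois actions on spaces of knots are due to Boavida de Brito and Horel \cite{BH}, building on Cirici and Horel \cite{CH}. They show that many differentials in the $p$-adic Sinha spectral sequence vanish, which explains why our range of primes should be expected. Their results do not address configuration space integrals. We construct the action differently, so that it is compatible with the circle. Bounding denominators by differences of eigenvalues is a known device, used for Drinfeld associators in \cite{APS}. Equivariant propagators appear in \cite{KW}, and circle localization for configuration spaces appears in \cite{Mos}. The new step here is the identification of the integrals with eigenvectors.

The best conceivable statement is that $r=1$ works for all $d\geq4$. We have neither proved nor disproved it. Our bound also does not cover $d=4$, except when $j=0$. Section \ref{Remarks} discusses both points.

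\subsection{Organization of the paper}
Section \ref{Basics} fixes conventions. In Section \ref{Punctured} we extend the integrals to punctured links and prove Theorem \ref{Iso}. Section \ref{Circle} treats the circle action, and Section \ref{Galois} the Galois action. In Section \ref{Results} we prove Theorem \ref{Main} and give examples.

\section{Basic definitions, conventions, and background}\label{Basics}

We recall spaces of links (Section \ref{Links}), the graph complex (Section \ref{Graphs}), and its quotient by free vertices (Section \ref{Chords}).

\subsection{Spaces of long links}\label{Links}
Let $L=\{1,\dots,m\}\times\R$. Choose a smooth positive function $\phi$ with $\phi(t)=1$ for $|t|\leq\frac12$ and $\phi(t)=|t|$ for $|t|\geq1$, and put
\[
f_0(i,t)=(t,\,i\phi(t),\,0,\dots,0).
\]
Then $\Lk$ is the space of embeddings $L\to\R^d$ that equal $f_0$ for $|t|\geq1$. The $2m$ ends point in distinct directions, as required in \cite{KMV,Koy}.

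Let $\Lkbar$ be the homotopy fiber over $f_0$ of the inclusion of $\Lk$ into the corresponding space of immersions. This inclusion is null-homotopic \cite[Section 3]{MV}. Hence $\Lkbar\to\Lk$ has a section, and we fix one, $s$.

\subsection{The graph complex}\label{Graphs}
We use the complex $\LD$ of \cite[Section 2]{Koy}, with real coefficients. A graph $\Gamma$ has \emph{segment vertices}, ordered along the strands of $L$, and \emph{free vertices}. Each segment vertex meets an edge, each free vertex has valence at least $3$, and each free vertex is connected by edges to a segment vertex. Self-loops are allowed at segment vertices only. Graphs with parallel edges, including two self-loops at one vertex, are zero. The orientation relations and signs are those of \cite{Koy} and depend only on the parity of $d$. The \emph{order} and \emph{defect} are
\[
n=|E|-|V_{free}|,\qquad k=2|E|-|V_{seg}|-3|V_{free}|\geq0 .
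\]
Note that $|V_{seg}|\leq 2n$. A \emph{chord diagram} is a graph without free vertices.

The differential $\delta$ is the signed sum of the contractions of the edges that meet a free vertex, and of the arcs of $L$ between consecutive segment vertices. It preserves the order. We write $\LD^n$ for the summand of order $n$, and we give a graph the degree $n(d-3)+k$. We have $\LD=\bigoplus_\vv G(\vv)$, where $\vv=(v_1,\dots,v_m)$ lists the numbers of segment vertices on the strands. Put $|\vv|=\sum v_i$.

Fix a closed form $\omega$ of degree $d-1$ on $S^{d-1}$ with integral $1$. We require it to be \emph{symmetric}, meaning that the antipodal map multiplies it by $(-1)^d$. For an edge $\eps$, let $\theta_\eps$ be the pullback of $\omega$ by the direction of $\eps$, or by the unit tangent vector if $\eps$ is a self-loop. Then $I(\Gamma)$ is the integral of $\prod_\eps\theta_\eps$ over all positions of the segment vertices on the link and of the free vertices in $\R^d$.

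\subsection{The chord part}\label{Chords}
The ring $H^*(\Conf_v(\R^d);\Z)$ is torsion-free. It is generated by classes $\omega_{ab}$ of degree $d-1$, subject to symmetry, $\omega_{ab}^2=0$, and the Arnold relations. Nonzero monomials correspond to forests, and the ring is a direct sum according to the set of indices that occur in a monomial.

Let $\Ar(\vv)\subset H^*(\Conf_{|\vv|}(\R^d);\Z)$ be the summand in which every index occurs. Contraction of arcs, with $\omega_{aa}=0$, makes $\CD=\bigoplus_\vv\Ar(\vv)$ a complex of free abelian groups. A monomial with $q$ factors has order $q$ and degree $q(d-1)-|\vv|$. For $q\geq1$ we have $|\vv|\geq q+1$. Thus
\begin{equation}\label{Line}
\CD^q\text{ vanishes in degrees greater than }q(d-2)-1\qquad(q\geq1),
\end{equation}
while $\CD^0=\Z$ lies in degree $0$.

Let $\LDbar$ be the quotient of $\LD$ by the graphs with a self-loop, and write $\overline G(\vv)$ for the image of $G(\vv)$. Define $\pi\colon\LDbar\to\CD\otimes\R$ by sending a chord diagram to its monomial and all other graphs to zero. We use the following theorem of Kontsevich, for which see \cite[Theorem 8.1]{LV}.

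\begin{theorem}\label{KLV}
Give $\overline G(\vv)$ the differential that contracts edges only. Then $\pi\colon\overline G(\vv)\to\Ar(\vv)\otimes\R$ is a quasi-isomorphism.
\end{theorem}

The cited statement allows isolated segment vertices, and ours is a direct summand of it. Self-loops play no part in edge contractions. So the cohomology of $G(\vv)$ is likewise the summand of $H^*(\Conf_{|\vv|}(\R^d)\times(S^{d-1})^{|\vv|};\R)$ in which every index occurs.

\section{Integrals on spaces of punctured links}\label{Punctured}

We puncture the strands (Section \ref{Holes}) and give graphs weights that are supported away from the punctures (Section \ref{Weights}). Integration is then a quasi-isomorphism for each set of punctures (Section \ref{Integrals}). This proves Theorem \ref{Iso} and reduces Theorem \ref{Main} to a question about a filtered complex (Section \ref{Filtration}).

\subsection{Punctured links and standard embeddings}\label{Holes}
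Choose disjoint nondegenerate closed intervals $K_0,K_1,\dots$ in $(-\frac12,\frac12)$. Let $\bar L=\{1,\dots,m\}\times[-\infty,\infty]$, with coordinate $1/t$ near the ends. For a finite nonempty set $A$ of indices, let $U_A$ be obtained from $\bar L$ by removing the $K_a$, $a\in A$, from every strand. We call $U=U_A$ a \emph{punctured domain}, and we write $S$ for its set of bounded components.

Let $\Emb(U)$ be the space of embeddings of the closure of $U\cap L$ in $\R^d$ that equal $f_0$ for $|t|\geq1$. Also put $\Emb(\bar L)=\Lk$. As in \cite{ALV}, it is convenient to have a smaller space as well.

\begin{definition}
For $d\geq3$, let $X^d(U)\subset\Emb(U)$ consist of the embeddings that equal $f_0$ on the unbounded components, and whose derivative on each bounded component is a constant positive multiple of $(1,0,\dots,0)$.
\end{definition}

Both spaces are contravariant in $U$, by restriction. Shrinking the components gives
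\[
\Emb(U)\simeq\Conf_S(\R^d)\times(S^{d-1})^S,\qquad X^d(U)\simeq\Conf_S(\R^d).
\]
Let $\overline{\Emb}(U)$ be the homotopy fiber over $f_0$ of the map from $\Emb(U)$ to immersions. The straight path from $f\in X^d(U)$ to $f_0$ consists of immersions. It gives a natural weak equivalence $X^d(U)\to\overline{\Emb}(U)$.

For a covariant functor $F$ from punctured domains to cochain complexes, let
\[
\Cech F=\bigoplus_{A}F(U_A)[\,|A|-1\,]
\]
be the total \v Cech complex. This construction preserves objectwise quasi-isomorphisms. If $F$ is also defined on $\bar L$, there is an augmentation $\Cech F\to F(\bar L)$. For a ring $R$, put
\[
\HH^d(R)=H\bigl(\Cech\, C^*(X^d(-);R)\bigr).
\]
Each $X^d(U)$ has finite type, so $\HH^d(R)=\HH^d(\Z)\otimes R$ when $R$ is flat over $\Z$. For $d\geq 4$ we have a map, natural in $R$,
\[
\rho\colon\HH^d(R)\cong H\bigl(\Cech\, C^*(\overline{\Emb}(-);R)\bigr)\longrightarrow H^*(\Lkbar;R)\xrightarrow{\ s^*\ }H^*(\Lk;R).
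\]

The next result is the convergence of embedding calculus in homology. We use it only for Theorem \ref{Iso}.

\begin{theorem}[Weiss \cite{Wei}; compare \cite{MV}]\label{Weiss}
For $d\geq4$, the augmentation
\[
\Cech\, C^*(\Emb(-);\R)\longrightarrow C^*(\Lk;\R)
\]
is a quasi-isomorphism.
\end{theorem}

Weiss proves that chains on embedding spaces form an analytic functor when the target dimension exceeds twice the source dimension plus one. Here this says that the cube formed with $\ell$ punctures is cartesian on chains in a range that tends to infinity with $\ell$. Theorem \ref{Weiss} is the dual statement for $\ell=\infty$.

\subsection{Weighted graphs}\label{Weights}
Let $U$ be a punctured domain or $\bar L$. Let $\Delta_\vv(U)$ be the space of weakly increasing sequences of $v_i$ points on the $i$-th strand, for all $i$, with all points in $U$. It is an open subset of a product of simplices. Put
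\[
\LD(U)=\bigoplus_\vv G(\vv)\otimes\Omega^*_c(\Delta_\vv(U)).
\]
We call the second factor the \emph{weight}. The differential is
\[
\delta(\Gamma\otimes\beta)=\sum_\eps\pm\,(\Gamma/\eps)\otimes\beta|_\eps\ \pm\ \Gamma\otimes d\beta ,
\]
with the signs of $\LD$ and the Koszul rule. Here $\beta|_\eps=\beta$ for an edge $\eps$. For an arc $\eps$, it is the restriction of $\beta$ to the face on which the arc has length zero. Extension by zero makes $\LD(U)$ covariant in $U$, and constant weights give an inclusion $\LD\subset\LD(\bar L)$.

Define $\LDbar(U)$ in the same way. Define $\CD(U;R)$ from $\Ar(\vv)$, using compactly supported sections of the sheaf of smooth singular $R$-cochains in place of forms. The map $\pi$ and integration over simplices give a natural chain map $\LDbar(U)\to\CD(U;\R)$. It is a quasi-isomorphism, by Theorem \ref{KLV} and the filtration by $|\vv|$, which is finite in each order.

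\begin{lemma}\label{Descent}
The maps $\Cech\LD(-)\to\LD(\bar L)\leftarrow\LD$ are quasi-isomorphisms. The same holds for $\LDbar$, and for $\CD$ with integer or real coefficients.
\end{lemma}
\begin{proof}
Filter by $|\vv|$. A set of $|\vv|$ points meets at most $|\vv|$ of the intervals $K_a$. So the open sets $\Delta_\vv(U_{\{a\}})$ cover $\Delta_\vv(\bar L)$, and their finite intersections are the $\Delta_\vv(U_A)$. The first map is therefore a quasi-isomorphism by Mayer--Vietoris with compact supports. The second is one because $\Delta_\vv(\bar L)$ is compact and contractible.
\end{proof}

\begin{lemma}\label{Local}
Let $U$ be a punctured domain. Then
\[
H(\CD(U;\Z))\cong H^*(\Conf_S(\R^d);\Z),\qquad H(\LD(U))\cong H^*\bigl(\Conf_S(\R^d)\times(S^{d-1})^S;\R\bigr).
\]
A monomial with index set $T\subset S$ corresponds to its chord diagram, with one vertex in each component $c\in T$. Its weight is the product over $c\in T$ of generators of $H^1_c(c)$.
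\end{lemma}
\begin{proof}
Each component of $\Delta_\vv(U)$ is a product over the components of $U$. An unbounded component containing $l\geq1$ points contributes the factor $[0,\infty)^l$. A bounded one contributes $\R\times[0,\infty)^{l-1}$. The compactly supported cohomology therefore vanishes unless the points lie in distinct bounded components.

Filter by $|\vv|$ and apply Theorem \ref{KLV} and the comment after it. The first page is the sum over $T\subset S$ of the summands with index set $T$. All of its classes are represented by combinations of the weighted chord diagrams in the statement. These are cocycles for the full differential, since they have no edge or arc that can be contracted within the support of the weight. So the spectral sequence collapses.
\end{proof}

\subsection{The integrals}\label{Integrals}
Define $I(\Gamma\otimes\beta)$ by integrating $\beta\wedge\prod_\eps\theta_\eps$ over the positions of the vertices. This is a form on $\Emb(U)$.

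\begin{proposition}\label{Stokes}\
\begin{enumerate}
\item For $d\geq4$, the map $I\colon\LD(U)\to\Omega^*(\Emb(U))$ is a chain map, natural in $U$.
\item For $d\geq3$ and punctured $U$, the same integrals define a natural chain map $J_d\colon\LDbar(U)\to\Omega^*(X^d(U))$.
\item For $d\geq4$, the map $J_d$ is independent of $\omega$ up to natural chain homotopy.
\end{enumerate}
\end{proposition}
\begin{proof}
The argument is that of \cite{CCL,KMV}. We give it in a form that can be reused in Section \ref{Circle}. Apply Stokes's theorem on the compactified configuration space. The faces on which exactly two vertices collide give the contractions in $\delta$, and parallel edges contribute zero because $\omega^2=0$. We must show that the other faces contribute nothing.

Suppose that $a$ segment vertices and $b$ free vertices collide, with $a+b\geq3$. Let $\Gamma'$ consist of these vertices and the edges that join two distinct ones. The face fibers over the configurations of the contracted graph, and the fiber is the space of infinitesimal configurations of $\Gamma'$. The weight and the forms of the other edges are pulled back from the base. There are three cases.

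\emph{Case I: $\Gamma'$ has a segment vertex of valence $0$ or a free vertex of valence at most $1$.} Moving that vertex, along its edge if it has one, does not change the direction of any edge. So the integrand has no component of top fiber degree.

\emph{Case II: $\Gamma'$ has a bivalent free vertex $x$, with neighbors $x'$ and $x''$.} Kontsevich's involution $x\mapsto x'+x''-x$ exchanges the directions of two edges and changes the sign of the fiber integral. So that integral is zero.

\emph{Case III: otherwise.} Now $\Gamma'$ has at least $(a+3b)/2$ edges. Their directions are determined by the infinitesimal configuration and, if $a>0$, by the tangent direction of the link. If $a=0$, the space of these data has dimension $db-d-1$. If $a>0$, it has dimension $a+db-2$ plus the dimension of the set of tangent directions.

On $\Emb(U)$ with $a>0$, the degree of $\prod_{\eps\in\Gamma'}\theta_\eps$ thus exceeds this dimension by at least $\frac12(d-3)(a+b-2)$. This is positive for $d\geq4$, so the form vanishes. On $X^d(U)$, the tangent direction lies on a fixed curve. In that case, and also when $a=0$, the dimension is at most $a+db-1$. The form vanishes because
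\begin{equation}\label{Count}
(d-1)\frac{a+3b}{2}-(a+db-1)=\frac12(d-3)(a+b)+1>0\qquad(d\geq3).
\end{equation}

Now suppose that $a$ segment vertices and $b$ free vertices escape to infinity. A self-loop at one of them has constant direction and gives zero. Otherwise at least $(a+3b)/2$ edges meet them. The directions of these edges are determined by the rescaled limiting configuration, which varies in a space of dimension $a+db-1$. So \eqref{Count} applies again.

On $X^d(U)$ the form of a self-loop is zero, as it has degree at least $2$ and is pulled back from a curve. This proves (1) and (2).

For (3), write $\omega'-\omega=d\eta$ with $\eta$ symmetric. Repeat the argument for (2) with the closed form $\omega+d(t\eta)$ on $[0,1]\times S^{d-1}$. Each dimension above grows by one. For $d\geq4$ the number in \eqref{Count} exceeds $1$, and self-loops and parallel edges still give zero. We get a natural chain map to $\Omega^*([0,1]\times X^d(U))$ that restricts to the two versions of $J_d$.
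\end{proof}

\begin{corollary}\label{LocalIso}
For punctured $U$, the maps $I$ and $J_d$ of Proposition \ref{Stokes} are quasi-isomorphisms. The complex $\LDbar{}^q(U)$ has cohomology only in degree $q(d-1)$. The maps $J_d$ and $\pi$ give a natural isomorphism $H(\CD^q(U;\Z))\cong H^{q(d-1)}(X^d(U);\Z)$.
\end{corollary}
\begin{proof}
Consider a weighted chord diagram as in Lemma \ref{Local}. Its integral is an average of pullbacks of one product of spherical forms, along evaluation maps that are all homotopic. So it represents the corresponding monomial, up to sign.
\end{proof}

By Lemma \ref{Descent} and Corollary \ref{LocalIso} we obtain, for $d\geq3$, an isomorphism
\[
J_d\colon H(\LDbar)\xrightarrow{\ \cong\ }\HH^d(\R).
\]

\begin{lemma}\label{Factor}
Let $d\geq4$, and let $\gamma\in\LD$ be a cocycle with image $\bar\gamma\in\LDbar$. Then $[I(\gamma)]=\rho(J_d[\bar\gamma])$.
\end{lemma}
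\begin{proof}
Lift $[\gamma]$ to $\Cech\LD(-)$ and integrate. The resulting class of $\Cech\,\Omega^*(\Emb(-))$ augments to $[I(\gamma)]$. Its restriction to $X^d(-)$ is $J_d[\bar\gamma]$. The inclusion $X^d(U)\subset\Emb(U)$ factors through $\overline{\Emb}(U)$. So the image of $J_d[\bar\gamma]$ in $H^*(\Lkbar;\R)$ is the pullback of $[I(\gamma)]$. Now apply $s^*$.
\end{proof}

\begin{theorem}\label{Iso}
For $d\geq4$, the map $I\colon H(\LD)\to H^*(\Lk;\R)$ is an isomorphism. It does not depend on $\omega$.
\end{theorem}
\begin{proof}
Consider the commutative square
\[
\begin{array}{ccc}
\Cech\LD(-)&\xrightarrow{\ I\ }&\Cech\,\Omega^*(\Emb(-))\\
\downarrow&&\downarrow\\
\LD(\bar L)&\xrightarrow{\ I\ }&\Omega^*(\Lk).
\end{array}
\]
The left, top and right maps are quasi-isomorphisms, by Lemma \ref{Descent}, Corollary \ref{LocalIso} and Theorem \ref{Weiss}. Hence so is the bottom map, and so is its restriction to $\LD$. Independence of $\omega$ follows from Lemma \ref{Factor} and Proposition \ref{Stokes}(3).
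\end{proof}

\subsection{The order filtration}\label{Filtration}
Let $\tau_{\leq}$ denote the canonical truncation of complexes. Put
\[
F_q(R)=\Cech\,\tau_{\leq q(d-1)}C^*(X^d(-);R),\qquad
E^q=\Cech\Bigl(H^{q(d-1)}(X^d(-);\Z)[-q(d-1)]\Bigr).
\]
For $R$ flat over $\Z$, the projection $F_q(R)/F_{q-1}(R)\to E^q\otimes R$ is a quasi-isomorphism. The image in $H(E^n\otimes R)$ of a class in $H(F_n(R))$ is its \emph{symbol}.

\begin{lemma}\label{Symbol}
We have $H(E^q)\cong H(\CD^q)$. The group $H(F_n(\R))$ injects into $\HH^d(\R)$, with image $\bigoplus_{q\leq n}J_dH(\LDbar{}^q)$. For a cocycle $\gamma\in\LDbar{}^n$, the symbol of $J_d[\gamma]$ is $[\pi\gamma]$.
\end{lemma}
\begin{proof}
By Corollary \ref{LocalIso}, the diagram $\CD^q(-;\Z)$ has cohomology in a single degree. So truncation connects it naturally to the diagram $H^{q(d-1)}(X^d(-);\Z)$. Lemma \ref{Descent} now gives the first claim.

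The diagram $\Omega^*(X^d(-))$ is quasi-isomorphic through $J_d$ to $\bigoplus_q\LDbar{}^q(-)$, and the $q$-th summand has cohomology only in degree $q(d-1)$. Hence truncation in degree $n(d-1)$ picks out the summands with $q\leq n$. The top summand was identified with $\CD^n(-;\R)$ by $\pi$, which gives the last claim.
\end{proof}

\section{Localization for a circle action}\label{Circle}

From now on $d\geq5$. Put $e=d-2\geq 3$ and write $\R^d=\R^e\times\C$, so that $f_0$ lies in $\R^e$. The circle rotates $\C$ and acts on $X^d(U)$ with fixed set $X^e(U)$. We construct equivariant integrals (Section \ref{Equivariant}) and use them to describe $J_dH(\LDbar{}^n)$ without reference to forms (Section \ref{Rational}).

\subsection{Equivariant integrals}\label{Equivariant}
We use the Cartan complex $\Omega^*_{S^1}$, with differential $d-u\iota_\xi$, where $\xi$ generates the rotation $t\mapsto \exp(2\pi it)$. Put $\kappa=i/2\pi$. The Mathai--Quillen form \cite{MQ}
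\[
\tau(\zeta)=\exp(-|\zeta|^2)\,(u+\kappa\,d\zeta\wedge d\bar\zeta)
\]
on $\C$ is equivariantly closed and has integral $1$. Choose a symmetric form $\omega_e$ on $S^{e-1}$ with integral $1$. For $(x,z)\in S^{d-1}\subset\R^e\times\C$, put
\[
\widetilde\omega=\omega_e(x/|x|)\wedge\tau(z/|x|).
\]
By the Gaussian decay, this extends smoothly by zero across $x=0$. It is equivariantly closed and symmetric, it has integral $1$, and $\widetilde\omega^2=0$. By Proposition \ref{Stokes}(3), we may define $J_d$ using $\omega=\widetilde\omega|_{u=0}$.

\begin{proposition}\label{Equiv}
Integration with $\widetilde\omega$ defines a natural $\R[u]$-linear quasi-isomorphism
\[
\widetilde J\colon\LDbar(U)[u]\longrightarrow\Omega^*_{S^1}(X^d(U))
\]
that reduces to $J_d$ modulo $u$.
\end{proposition}
\begin{proof}
Fiber integration commutes with $\iota_\xi$. So we again need only examine the faces in the proof of Proposition \ref{Stokes}. The two-vertex faces and Cases I and II are unchanged.

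In Case III and at infinity, the product of the relevant edge forms contains the product of the corresponding pullbacks of $\omega_e$. Work on the dense set where all these edges have nonzero projection to $\R^e$. There this factor depends only on the projection of the configuration to $\R^e$. It vanishes by \eqref{Count} with $e$ in place of $d$. By continuity, the whole product vanishes. The factor $\omega_e$ also kills self-loops.

Thus $\widetilde J$ is a chain map. Both complexes are bounded below and free over $\R[u]$, and $\widetilde J$ is a quasi-isomorphism modulo $u$. Hence it is a quasi-isomorphism.
\end{proof}

The next computation is the reason for using a Gaussian. It is related to the vanishing of squares of Gaussian graph forms in \cite{BG}.

\begin{lemma}\label{Gauss}
Let $M$ be a real $l\times b$ matrix of rank $b$. For $y\in(0,\infty)^l$ and $z\in\C^b$, put $\zeta_\eps=(Mz)_\eps/y_\eps$. Then, as forms on $(0,\infty)^l$,
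\[
\int_{\C^b}\ \prod_{\eps=1}^l\tau(\zeta_\eps)=u^{l-b}.
\]
\end{lemma}
\begin{proof}
Put $B=\operatorname{diag}(y)^{-1}M$ and $h=B^TB$. Only the diagonal factor of $B$ varies. Hence $B^TdB=\frac12dh$ and $dB^T\wedge dB=0$. With $\eta=dz+\frac12h^{-1}dh\,z$, these identities give
\[
\sum_\eps d\zeta_\eps\wedge d\bar\zeta_\eps=\eta^Th\,\bar\eta-\tfrac14z^Tdh\,h^{-1}dh\,\bar z .
\]
The integrand is therefore
\[
u^l\exp(-z^TQ\bar z)\,\exp\Bigl(\frac\kappa u\,\eta^Th\,\bar\eta\Bigr),\qquad Q=h+\frac{\kappa}{4u}\,dh\,h^{-1}dh .
\]
The part of the second exponential of top fiber degree is $u^{-b}\det h\,\prod_v\kappa\,dz_v\wedge d\bar z_v$. The Gaussian integral then equals
\[
u^{l-b}\,\frac{\det h}{\det Q}=u^{l-b}\det\Bigl(1+\frac{\kappa}{4u}\Theta^2\Bigr)^{-1},\qquad\Theta=h^{-1}dh .
\]
Since $\Theta$ is a matrix of $1$-forms, $\tr\Theta^{2i}=0$ for all $i\geq1$. So the last determinant is $1$.
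\end{proof}

\begin{proposition}\label{Restrict}
If $\alpha\in\LDbar(U)$ has order $n$, then $\widetilde J(\alpha)|_{X^e(U)}=u^nJ_e(\alpha)$.
\end{proposition}
\begin{proof}
The dimensions $d$ and $e$ have the same parity, so the two graph complexes agree up to regrading. On $X^e(U)$, all segment vertices have $\C$-coordinate zero. The $\C$-components of the edges are then $Mz$, where $z$ lists the $\C$-coordinates of the free vertices and $M$ is the incidence matrix. Every free vertex is connected to a segment vertex, so $M$ has rank $|V_{free}|$.

Integrate over $z$ first. Apply Lemma \ref{Gauss}, with $y_\eps$ the length of the $\R^e$-component of $\eps$. This gives the factor $u^{|E|-|V_{free}|}=u^n$, and the remaining integral is $J_e(\alpha)$.
\end{proof}

\subsection{A rational splitting}\label{Rational}
Define $\HH^d_{S^1}(R)$ like $\HH^d(R)$, using cochains on the Borel construction. Forgetting the action and restricting to the fixed set give maps
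\[
\HH^d(R)\xleftarrow{\ \ \mathrm{for}\ \ }\HH^d_{S^1}(R)\xrightarrow{\ \ \mathrm{res}\ \ }\HH^e(R)[u].
\]
For a field $K$ of characteristic zero, put
\[
W_n(K)=\mathrm{for}\bigl(\mathrm{res}^{-1}(u^n\HH^e(K))\bigr).
\]
Here $u^n\HH^e(K)$ consists of the terms with exactly the $n$-th power of $u$. By construction, $W_n(K)=W_n(\Q)\otimes K$.

\begin{proposition}\label{Split}
Over $K$, the map $\mathrm{res}$ is injective. We have $H(F_n(K))=\bigoplus_{q\leq n}W_q(K)$, and the symbol maps $W_n(K)$ isomorphically onto $H(E^n\otimes K)$. Moreover $W_n(\R)=J_dH(\LDbar{}^n)$.
\end{proposition}
\begin{proof}
It suffices to treat $K=\R$. The maps $\widetilde J$ and $J_e$ identify both $\HH^d_{S^1}(\R)$ and $\HH^e(\R)[u]$ with $\bigoplus_qH(\LDbar{}^q)[u]$. By Proposition \ref{Restrict}, $\mathrm{res}$ becomes multiplication by $u^q$ on the $q$-th summand. So it is injective, and
\[
\mathrm{res}^{-1}(u^n\HH^e(\R))=\bigoplus_{q\leq n}u^{n-q}\,\widetilde JH(\LDbar{}^q).
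\]
Setting $u=0$ leaves $J_dH(\LDbar{}^n)$. The other claims follow from Lemma \ref{Symbol}.
\end{proof}

The same argument applies to a single punctured domain $U$ in place of the \v Cech complex. Then $\mathrm{res}$ is again injective, and $W_q(K)$ is all of $H^{q(d-1)}(X^d(U);K)$.

\section{A Galois action}\label{Galois}

We show that the spaces $X^d(U)$ are built from varieties over $\Q$, and we compute the resulting action on the subspaces $W_q$. Fix a prime $p$ and a unit $\lambda\in\Z_p^\times$.

We use the following form of Artin's comparison theorem \cite[XI, Th\'eor\`eme 4.4]{SGA4}. See \cite[Section 3]{CH} for a treatment at the level of cochains. There is a contravariant functor $C^*_{et}$ from smooth varieties over $\Q$ to nonnegatively graded complexes of $\Z_p[t]$-modules with two properties.
\begin{enumerate}
\item As a complex of $\Z_p$-modules, $C^*_{et}(Y)$ is connected to $C^*(Y(\C);\Z_p)$ by natural quasi-isomorphisms.
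\item On the cohomology $\Z_p[u]$ of the simplicial variety $B\mathbb{G}_m$, we have $t\cdot u^i=\lambda^iu^i$.
\end{enumerate}
One takes \'etale cochains of $Y_{\overline\Q}$ and lets $t$ be an element of $\mathrm{Gal}(\overline\Q/\Q)$ with cyclotomic character $\lambda^{-1}$.

\begin{lemma}\label{Boxes}
Let $X$ be an open subset of a product $P\times Y$. For a singular simplex $\sigma$ of $P$, put $Y_\sigma=\{y:\im\sigma\times\{y\}\subset X\}$. Then the total complex of $[l]\mapsto\prod_{\dim\sigma=l}C^*(Y_\sigma;R)$ is quasi-isomorphic to $C^*(X;R)$, naturally for product maps.
\end{lemma}
\begin{proof}
Consider the bisimplicial set of pairs of singular simplices $(\sigma,\sigma')$ with $\im\sigma\times\im\sigma'\subset X$. By compactness, its diagonal consists of the singular simplices of $X$ that lie in some open box $P'\times Y'\subset X$. These boxes cover $X$. Apply the Eilenberg--Zilber theorem and the theorem on small simplices.
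\end{proof}

\begin{proposition}\label{Action}
The diagram $C^*(X^d(-);\Z_p)$ is quasi-isomorphic to a diagram of complexes of $\Z_p[t]$-modules. The element $t$ acts by $\lambda^q$ on $H^{q(d-1)}(X^d(U);\Z_p)$ and on $W_q(\Q_p)$.
\end{proposition}
\begin{proof}
Write a point of $X^d(U)$ as $(x,z)$. Here $x$ is its $\R^e$-component, which varies in a space $P(U)\cong(\R^e\times\R_{>0})^S$. The $\C$-component is locally constant, so it is a vector $z\in\C^S$. We set $z_c=0$ on the unbounded components. The pair $(x,z)$ is an embedding exactly when $z_c\neq z_{c'}$ for all distinct components $c,c'$ whose images under $x$ meet.

Thus $X^d(U)$ is open in $P(U)\times\C^S$. Each $Y_\sigma$ in Lemma \ref{Boxes} is the complement of some of the hyperplanes $z_c=z_{c'}$ and $z_c=0$. It is therefore the set of complex points of a smooth variety over $\Q$. The simplicial operators act by inclusions of such varieties. Restriction to a smaller domain is a product map, which on $\C^S$ repeats coordinates and inserts zeros. So we may replace each $C^*(Y_\sigma;\Z_p)$ by $C^*_{et}(Y_\sigma)$. This gives the required diagram.

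Scaling $z$ is an algebraic action of $\mathbb{G}_m$ on all the $Y_\sigma$. Apply the same construction to each term $(\C^\times)^l\times X^d(U)$ of the bar construction. This gives an action of $t$ on equivariant cochains. Apply it also to $(\C^\times)^l\times X^e(U)$, where $X^e(U)$ is open in $P(U)\times\{0\}$. The maps $\mathrm{for}$ and $\mathrm{res}$ come from morphisms over $\Q$, so they commute with $t$.

The model so obtained for the fixed set is $\Hom(C_*(X^e(U)),C^*_{et}(B\mathbb{G}_m))$, with $t$ acting through the second argument. Hence $t$ acts by $\lambda^q$ on $u^q\HH^e(\Q_p)$. Since $\mathrm{res}$ is injective, $t$ acts by $\lambda^q$ on the preimage of this subspace, and so on $W_q(\Q_p)$.

The same argument for a single $U$ shows that $t$ acts by $\lambda^q$ on $H^{q(d-1)}(X^d(U);\Q_p)$. It then does so on the torsion-free group $H^{q(d-1)}(X^d(U);\Z_p)$.
\end{proof}

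\section{The main result}\label{Results}

We prove the main theorem in Section \ref{Proof}, discuss its limits in Section \ref{Remarks}, and evaluate it in some cases in Section \ref{Examples}.

\subsection{Proof of the main result}\label{Proof}

\begin{theorem}\label{Main}
Let $d\geq5$. Let $\gamma\in\LD$ be a cocycle of order $n\geq1$ and defect $k$ in which all chord diagrams have integer coefficients. Put $j=\max(0,\lfloor(n-k-1)/(d-2)\rfloor)$ and $r=w_1\cdots w_j$. Then $r\,[I(\gamma)]$ lies in the image of
\[
H^{n(d-3)+k}(\Lk;\Z)\longrightarrow H^{n(d-3)+k}(\Lk;\R).
\]
\end{theorem}
\begin{proof}
Put $D=n(d-3)+k$. By hypothesis, $\pi\bar\gamma$ is a cocycle of the integral complex $\CD^n$. Let $\sigma\in H^D(E^n)$ be its class. By Proposition \ref{Split} there is a unique $y\in W_n(\Q)$ with symbol $\sigma$. By Lemma \ref{Symbol}, this $y$ equals $J_d[\bar\gamma]$ over $\R$. By Lemma \ref{Factor}, it suffices to show that $ry$ is in the image of $\HH^d(\Z)$. The quotient of $\HH^d(\Q)$ by this image is a torsion group. So it suffices to show that $ry$ is in the image of $\HH^d(\Z_p)$ for each prime $p$.

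Let $\lambda$ be a topological generator of $\Z_p^\times$ if $p$ is odd, and let $\lambda=3$ if $p=2$. In both cases $\nu_p(\lambda^i-1)=\nu_p(w_i)$ for all $i\geq1$. Hence
\[
\Lambda=\prod_{i=1}^j(\lambda^n-\lambda^{n-i})
\]
is $r$ times a unit of $\Z_p$.

By Proposition \ref{Action}, we may regard $F_q=F_q(\Z_p)$ as a complex of $\Z_p[t]$-modules. The quotient $F_q/F_{q-1}$ is quasi-isomorphic to $E^q_p=E^q\otimes\Z_p$, on which $t$ is the scalar $\lambda^q$.

For $i>j$ we have $i(d-2)>n-k-1$, that is, $(n-i)(d-2)-1<D$. By \eqref{Line} and Lemma \ref{Symbol}, the complex $F_{n-j-1}$ has no cohomology in degrees $\geq D$. Thus
\begin{equation}\label{Cut}
H^D(F_n)\cong H^D(F_n/F_{n-j-1}).
\end{equation}
In the derived category of $\Z_p[t]$, consider the triangle
\[
F_{n-1}/F_{n-j-1}\longrightarrow F_n/F_{n-j-1}\longrightarrow E^n_p\xrightarrow{\ \partial\ }(F_{n-1}/F_{n-j-1})[1].
\]
On $\Hom(E^n_p,E^{n-i}_p[1])$, the element $t$ acts as $\lambda^n$ through the source and as $\lambda^{n-i}$ through the target. So $\lambda^n-\lambda^{n-i}$ annihilates this group. The long exact sequences of the filtration now show that $\Lambda\partial=0$. Hence multiplication by $\Lambda$ on $E^n_p$ lifts to a morphism $E^n_p\to F_n/F_{n-j-1}$ in this derived category.

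Apply this morphism to $\sigma$ and use \eqref{Cut}. We obtain a class $y_p\in H^D(F_n)$ with symbol $\Lambda\sigma$ and with $ty_p=\lambda^ny_p$. The powers of $\lambda$ are distinct. So, by Propositions \ref{Split} and \ref{Action}, the $\lambda^n$-eigenspace of $H(F_n(\Q_p))$ is $W_n(\Q_p)$. A class in $W_n(\Q_p)$ is determined by its symbol. Therefore $y_p$ maps to $\Lambda y$, and $ry$ is in the image of $\HH^d(\Z_p)$.
\end{proof}

\begin{corollary}
Let $d$ and $\gamma$ be as in Theorem \ref{Main}.
\begin{enumerate}
\item If $n-k\leq d-2$, then $[I(\gamma)]$ is integral.
\item If $n-k\leq(p-1)(d-2)$, then $[I(\gamma)]$ is $p$-integral.
\item The number $r$ divides $n!\,2^{n-1}$.
\end{enumerate}
\end{corollary}
\begin{proof}
In (1) we have $j=0$. In (2) we have $j<p-1$, so $p\nmid r$. For (3), note that $3j\leq n-1$. For odd $p$ this gives
\[
\nu_p(r)=\sum_{a\geq0}\Bigl\lfloor\frac{j}{p^a(p-1)}\Bigr\rfloor\leq\sum_{a\geq0}\Bigl\lfloor\frac n{p^{a+1}}\Bigr\rfloor=\nu_p(n!).
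\]
Also $\nu_2(r)=j+\lfloor j/2\rfloor+\nu_2(j!)\leq n-1+\nu_2(n!)$.
\end{proof}

\subsection{Remarks on low dimensions and on sharpness}\label{Remarks}
For $d=4$ the fixed set of the circle consists of embeddings in $\R^2$. There the count \eqref{Count} fails, so Proposition \ref{Equiv} is not available. If $j=0$, the conclusion of Theorem \ref{Main} still holds. Indeed, the symbol is then an isomorphism $H^D(F_n(R))\to H^D(E^n\otimes R)$ for $R=\Z$ and $R=\R$, and Section \ref{Punctured} suffices. For other cocycles in $\R^4$ we do not improve on the factor in \cite{Koy}.

We do not know whether $r$ is optimal when $j>0$. In fact we know no integer-valued cocycle with $d\geq4$ whose integral fails to be an integral class. For $d=3$, denominators do occur, and our condition on primes would read $p\leq n-k$. This is sharp. The sum of all diagrams with $n$ chords between two strands integrates to the $n$-th power of the linking number divided by $n!$. Marino and Salvatore \cite{MS} have also shown that the mod-$2$ Sinha spectral sequence does not collapse for $d=3$.

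\subsection{Basic examples}\label{Examples}

\begin{example}[Trivalent cocycles in $\R^5$]
Let $d=5$ and $k=0$. Then $r=1$ for $n\leq3$, $r=2$ for $4\leq n\leq6$, $r=48$ for $7\leq n\leq9$, and $r=96$ for $10\leq n\leq12$. In order $6$, the factor in \cite{Koy} is at least $6!\,2^5=23040$.
\end{example}

\begin{example}[A fixed cocycle in varying dimension]
An integer-valued cocycle defines a class in every dimension $d\geq4$ of the appropriate parity. By Theorem \ref{Iso}, all these classes are nonzero unless the cocycle is exact over $\R$. They are integral once $d\geq n-k+2$. For instance, Sakai's cocycle \cite{Sak} has order $3$ and defect $1$, so its integral is an integral class for every odd $d\geq5$.
\end{example}

\end{document}
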